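\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\bn}{\mathbf n}
\newcommand{\bd}{\mathbf d}
\newcommand{\bm}{\mathbf m}
\newcommand{\bw}{\mathbf w}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Modularity of Icosahedral Representations]{On the Modularity of Icosahedral Galois Representations over Arbitrary Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann hypothesis for Dedekind zeta functions, we show that an irreducible complex 2-dimensional Galois representation of any number field is modular if its twists by characters of finite order have entire $L$-functions. Proofs of both hypotheses have recently been announced. Granting them, the strong Artin conjecture holds in dimension two over every number field. The proof replaces the missing twists of infinite order by expansion in $SL_2(\mathbb F_p)$ and an analytic form of level lowering.
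\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, and consider a continuous irreducible representation
\[ \rho: G_F \to GL_2(\mathbb C). \]
Artin conjectured that $L(s,\rho)$ is entire. Langlands conjectured more, namely that $\rho$ is modular: there is a cuspidal automorphic representation of $GL_2(\mathbb A_F)$ which corresponds to $\rho$ at every place. This is the strong Artin conjecture. It is a theorem of Langlands \cite{La} and Tunnell \cite{Tu} unless the projective image of $\rho$ is the icosahedral group $A_5$.

We ask whether Artin's conjecture implies that of Langlands. Write ERH for the Riemann hypothesis for the Dedekind zeta functions of all number fields. Our main result is the following.

\begin{thmA}
Assume ERH. Let $F$ be any number field, and let $\rho: G_F \to GL_2(\mathbb C)$ be a continuous representation such that
\begin{enumerate}
\item $\rho$ is irreducible;
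\item $L(s,\rho\otimes\chi)$ is entire for every character $\chi$ of $G_F$ of finite order.
\end{enumerate}
Then $\rho$ is modular.
\end{thmA}

Both ERH and Artin's conjecture for representations with finite image have been announced. They are stated together in \cite[Theorem 1.1]{Liu}, which also describes the work of OpenAI, of Alp\"oge and a collaborator, and of Chen on these problems. We have not checked those proofs, so we keep the two statements as hypotheses. They give the following application.

\begin{thmB}
Assume ERH and Artin's conjecture for representations with finite image. Let $F$ be any number field.
\begin{enumerate}
\item Every continuous irreducible 2-dimensional complex representation of $G_F$, or of the Weil group of $F$, is modular.
\item If $\mathrm{Gal}(E/F)$ is $A_5$ or $SL_2(\mathbb F_5)$, then each of its irreducible representations corresponds at almost all places to an automorphic representation.
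\end{enumerate}
\end{thmB}

The first modular icosahedral representation was found by Buhler \cite{Bu}. Infinite families over $\mathbb Q$ were given in \cite{BDST} and, with wild ramification at 5, by Goins \cite{Go}. All odd representations were treated over $\mathbb Q$ in \cite{KW} and over totally real fields in \cite{PS}. These methods need holomorphic forms of weight one, so they say nothing when $F$ has a complex place or $\rho$ is even at a real place.

The converse theorem of Weil and Jacquet--Langlands \cite[Theorem 11.3]{JL} has no such restriction, but it requires the twists by all Hecke characters. Over $\mathbb Q$ these have finite order up to a power of the norm, so Theorem A is classical there; Booker \cite{Bo} showed that even the trivial twist suffices. Every other number field has further Hecke characters. The corresponding twists are not Artin $L$-functions, and \cite{Liu} does not cover them. The refinements in \cite{BK} and \cite{Un} reduce to unramified twists, which still include characters of infinite order.

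The obstacle is the group of units. A character of finite order must be trivial on the totally positive units, and for a typical modulus very few characters are. Following Rohrlich \cite{Ro} and Luo--Rudnick--Sarnak \cite{LRS}, we use a sparse set of moduli $q$ for which the units have small image. The hypothesis then gives the functional equation of an additive twist by $a/q$, but only after averaging $a$ over its multiples by units. We show that the terms of this average are nearly uncorrelated, using the theorem of Bourgain and Gamburd \cite{BG}. This yields an approximate automorphic form of very large level. We then remove the auxiliary primes from the level and pass to a limit.

The paper is arranged as follows. Section 2 introduces the Whittaker series of $\rho$. Section 3 constructs the auxiliary primes; it is the only place where ERH is used. Section 4 contains the correlation estimates. In Section 5 we lower the level, and in Section 6 we prove the two theorems.

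\tableofcontents

\section{Whittaker Series}

We assume the hypotheses of Theorem A throughout. In this section we translate them into an identity for additive twists.

\subsection{Notation}

Let $S$ be a finite set of places containing the infinite places and those where $\rho$ or $F/\mathbb Q$ ramifies, so large that the ring $\OO$ of $S$-integers is principal. We identify ideals of $\OO$ with generators. Put $F_S=\prod_{v\in S}F_v$ and $|y|=\prod_{v \in S}|y_v|_v$, so that $|q|=\#(\OO/q)$. The lattice $\OO\subset F_S$ is self-dual for the standard character $\psi$. Put
\[ U=\OO_F^\times, \qquad T=\{\tau\in F_\infty^\times: |\tau|=1\}, \]
so that $T/U$ is compact. We write $h$ for the absolute logarithmic height. There are $\exp(O(H))$ elements of $F$ of height at most $H$, for $H\ge1$.

For $R>0$ let $[R]\in F_S^\times$ be the element of module $R$ with equal positive components at the infinite places and component 1 elsewhere. Each class in $F_S^\times/\OO^\times$ has a representative $y$ with $y/[\,|y|\,]$ in a fixed compact set; we choose one and call it reduced. A box in $F_S$ is a product of discs. Since nonzero elements of $\OO$ have module at least 1, a box of volume $\Delta$ contains
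\begin{equation}\label{spacing}
\begin{aligned}
&O(1+\Delta|q|) && \text{fractions with denominator $q$, and}\\
&O(1+\Delta R^2) && \text{fractions with a denominator of module at most $R$.}
\end{aligned}
\end{equation}
In $G=GL_2(F_S)$ denote
\[ \bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \overline\bn(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad \bd(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad \bw=\begin{pmatrix}0&-1\\1&0\end{pmatrix}, \]
and $\bm(a,q)=\bn(a/q)\,\bd(1/q)$.

Let $\pi=\otimes\pi_v$ be attached to $\rho$ by the local Langlands correspondence. It is tempered, with central character $\omega=\det\rho$. Let $\lambda(\beta)$ be the Dirichlet coefficient of $L^S(s,\rho)$ at $\beta\OO$. It is bounded by the divisor function. Since $\rho$ is irreducible, $L(s,\rho\otimes\overline\rho)$ has a simple pole at $s=1$, and the mean of $|\lambda|^2$ over ideals exists and is positive.

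For a smooth vector $W$ in the Whittaker model of $\pi_S$, write $W(y)=W(\bd(y))$. Then $W(y)\ll\prod_v|y_v|_v^{1/3}(1+|y_v|_v)^{-A}$ for every $A$. It follows that
\begin{equation}\label{rankin}
\sum_{\beta\in\OO-\{0\}}\frac{|\lambda(\beta)|^2}{|\beta|}\,|W(\beta y)|^2\ll1,
\end{equation}
with a constant controlled by a continuous seminorm of $W$. The mean of this sum over $\{|y|=R\}/\OO^\times$ tends, as $R\to0$, to a fixed multiple of $\int|W(y)|^2\,d^\times y$. We call the limit $\|W\|^2$; this norm is $G$-invariant. The Whittaker series is
\[ \varphi(g)=\varphi_W(g)=\sum_{\beta\in\OO-\{0\}}\lambda(\beta)\,|\beta|^{-1/2}\,W(\bd(\beta)g),\qquad g\in G. \]
It is invariant on the left under the upper triangular group $B(\OO)$. We put $\varphi^*(g)=\varphi(g\bw)$.

\subsection{Additive Twists}

For $a\in(\OO/q)^\times$ with inverse $\bar a$, and $y\in F_S^\times$, define
\[ \begin{aligned} f_q(a,y)&=\varphi(\bm(a,q)\bd(y))=\sum_\beta\lambda(\beta)|\beta|^{-1/2}\,\psi(\beta a/q)\,W(\beta y/q),\\ f_q^*(a,y)&=\varphi(\bm(-\bar a,q)\,\bw\,\bd(y)). \end{aligned} \]
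The first formula makes sense for all $a$. Both functions depend on $q$ only through its ideal, and both are unchanged when $(a,y)$ is multiplied by an element of $\OO^\times$. Call $W$ admissible if $W(y)$ has compact support in $F_S^\times$ and is invariant under the local units at the finite places of $S$. For such $W$ and $u\in U$, replacing $a$ by $ua$ has the same effect as dividing $y$ by the image of $u$ in $T$.

\begin{proposition}\label{hypothesis}
Let $W$ be admissible, and let $U'\subseteq U$ be a subgroup of finite index which is trivial modulo $q$. Then
\[ \int_{T/U'}(f_q-f_q^*)(a,y\tau)\,d\tau=0. \]
\end{proposition}

\begin{proof}
Extend $W$ by the spherical vector outside $S$, and extend $\varphi$ to $GL_2(\mathbb A_F)$ as the sum of $W(\bd(\beta)g)$ over $\beta\in F^\times$. If $\chi$ has finite order, the completed $L$-function of $\rho\otimes\chi$ is entire. By Brauer's theorem it has the expected functional equation and finite order, so it is bounded in vertical strips. Mellin inversion, as in the proof of \cite[Theorem 11.3]{JL}, shows that for each $g$ the function
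\[ x\mapsto\varphi(\bd(x)g)-\varphi(\bw\,\bd(x)g) \]
on the compact group $\mathbb A_F^1/F^\times$ is orthogonal to $\chi$. (One passes from $K$-finite to smooth vectors by continuity.) Every character of this group which is trivial on $T$ has finite order. Hence the function has mean zero along $T$.

Take $g=\bd(y)$ at $S$ and $g=\bm(a,q)^{-1}$ elsewhere. Since
\begin{equation}\label{bruhat}
\bm(-\bar a,q)\,\bw\,\bm(a,q)^{-1}\in SL_2(\OO),
\end{equation}
the value of the function at $\tau\in T$ is $(f_q-f_q^*)(a,y\tau)$.
\end{proof}

\subsection{Mean Values}

Give the group $\{\bn(\theta)\bd(y)\}$ a left invariant metric. For $R\ge1$, let $\mathcal R(R)$ be a region in which $\theta$ and $[R]y$ lie in fixed compact subsets of $F_S$ and $F_S^\times$. Partition it into $O(R)$ cells of bounded diameter, with boundedly many meeting any unit ball. In each cell $\theta$ lies in a box of volume $O(1/R)$. For nonzero $s\in\OO$, define a function $\Phi(g)$ on $\OO/s$ by
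\[ \Phi(g)(b)=\varphi(\bm(b,s)g),\qquad \|\Phi(g)\|^2=\frac1{|s|}\sum_b|\Phi(g)(b)|^2. \]
Define $\Phi^*$ from $\varphi^*$ in the same way.

\begin{proposition}\label{cells}
Uniformly in $s$, the sum over the cells of $\sup\|\Phi\|^2$ is $O(R)$. The sum over the cells of $\sup\|\Phi(g)-\Phi(g')\|^2$, for $g,g'$ at distance at most $\vartheta$, is $O(\vartheta^2R)$.
\end{proposition}

\begin{proof}
By Parseval, the mean of $\|\Phi(\bn(\theta)\bd(y))\|^2$ over $\theta\in F_S/\OO$ is the sum \eqref{rankin} at $y/s$. The same holds for the derivatives of $W$. Apply Sobolev's inequality on a ball around each cell.
\end{proof}

Say $q=es$, where $e$ and $y$ are reduced, $|e|\asymp R$, $|y|\asymp Y$ and $1\le Y\le R$. Write $a\equiv e(\alpha+b)$ and $-\bar a\equiv e(\alpha'+b')$ modulo $q$. Here $b,b'\in\OO/s$, and $\alpha,\alpha'$ are fractions of exact denominator $e$ in a fixed bounded fundamental domain for $F_S/\OO$. Then
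\begin{equation}\label{split}
\begin{aligned}
f_q(a,y)&=\Phi\bigl(\bn(\alpha)\bd(y/e)\bigr)(b),\\
f_q^*(a,y)&=\omega(y)\,\Phi^*\bigl(\bn(\alpha')\bd(1/ye)\bigr)(b').
\end{aligned}
\end{equation}
The two points lie in $\mathcal R(R/Y)$ and $\mathcal R(RY)$. Let $\langle\cdot,\cdot\rangle_q$ be $|q|^{-1}$ times the usual inner product of functions of $a\in(\OO/q)^\times$. Then \eqref{spacing} and Proposition \ref{cells} give
\begin{equation}\label{trivial}
\langle f_q,f_q\rangle_q\ll1,\qquad\langle f_q^*,f_q^*\rangle_q\ll Y,\qquad\frac1R\sum_{|e|\asymp R}\langle f_{es}^*,f_{es}^*\rangle_{es}\ll1.
\end{equation}

\section{Auxiliary Primes}

In this section we construct many primes modulo which $U$ has small image. From now on $t$ is a large parameter, $o(1)$ refers to $t\to\infty$, and $c,C$ are positive constants independent of $t$. Under ERH, the number of primes of norm at most $t$ which split completely in a Galois extension $E/F$ is
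\begin{equation}\label{chebotarev}
\frac{\mathrm{Li}(t)}{[E:F]}+O_F\bigl(t^{1/2}\log(t\cdot\mathrm{rd}_E)\bigr),
\end{equation}
where $\mathrm{rd}_E$ is the root discriminant; see \cite[Th\'eor\`eme 4]{Se}.

\subsection{Shifted Primes}

The following argument is of the kind used over $\mathbb Q$ in \cite{Po} and \cite{Fr}.

\begin{proposition}\label{shifted}
There is $0<\delta<1/20$ with the following properties. Let $\PP_0$ be the set of primes $p$ of degree one with $t<|p|\le2t$ such that $|p|-1$ has no prime factor above $t^{1/2-\delta}$.
\begin{enumerate}
\item $\#\PP_0\gg t/\log t$.
\item If $N\le t^{\delta/10}$ is a prime power and $x\in U$ is not an $N$th power in $F(\mu_N)$, then $x\not\equiv1$ modulo $\gg t/(N\log t)$ primes of $\PP_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof the constants do not depend on $\delta$. Let $\ell$ run over the rational primes in $[t^{1/2-2\delta},t^{1/2-\delta}]$, so that $\sum1/\ell\asymp\delta$. Ramification at $\ell$ shows that $x$ is not an $N$th power in $F(\mu_{N\ell})$. As $x$ is a unit, the field $F(\mu_{N\ell},x^{1/N})$ has root discriminant $t^{O(1)}$. By \eqref{chebotarev}, there are $\gg t/(N\ell\log t)$ primes of degree one and norm in $(t,2t]$ which split completely in the first field but not in the second. Each prime occurs for at most two values of $\ell$. We obtain $\gg\delta t/(N\log t)$ primes, and $x\not\equiv1$ modulo each.

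If such a prime is not in $\PP_0$, then $|p|-1=N\ell a\ell'$ with $\ell'>t^{1/2-\delta}$ prime and $a\le2t^{3\delta}$. For given $\ell$ and $a$, the upper bound sieve leaves $O\bigl(t/(\phi(N\ell a)\log^2t)\bigr)$ values of $\ell'$. The total is $O(\delta^2t/(N\log t))$. This proves (2) for small $\delta$. For (1), take $N=1$ and omit $x$.
\end{proof}

\subsection{The Image of the Units}

Given a set $\PP$ of primes, let $U(\PP)$ be the group of units which are trivial modulo all of them. The weight of a class in $U/U(\PP)$ is the number of $p\in\PP$ modulo which it is nontrivial.

\begin{proposition}\label{pool}
Put $\Theta=t^{1/2+7\delta/8}$. There is $\PP\subseteq\PP_0$ with $\#\PP\gg t/\log t$ such that the following hold.
\begin{enumerate}
\item $\log[U:U(\PP)]\ll t^{1/2-\delta}$.
\item $U(\PP)$ is trivial modulo every prime power of norm at most $t^{\delta/20}$.
\item A nontrivial class has weight at least $\Theta/2$. The number of classes of weight at most $k$ is $\exp(O(k\Theta^{-1}\log t))$.
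\item If $u\in U$, $z\in F^\times-U$ and $h(z)\le t^{1/2-\delta/3}$, then $z\equiv u$ modulo only $o(\#\PP)$ primes of $\PP$, uniformly in $u$ and $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The least common multiple of the $|p|-1$, for $p\in\PP_0$, is $\exp(O(t^{1/2-\delta}))$. So (1) holds for every subset. Choose $\PP$ to maximize $\#\PP-\Theta\log[U:U(\PP)]$. Comparison with $\PP_0$ shows that only $O(t^{1-\delta/8})$ primes are lost.

We prove (2). By Proposition \ref{shifted}, an element $x\in U(\PP)$ is an $N$th power in $F(\mu_N)$ for all prime powers $N\le t^{\delta/10}$. Let $w$ be the number of roots of unity in $F$. It kills $H^1(F(\mu_N)/F,\mu_N)$, so $x^w$ is an $N$th power in $F$. Thus $x=\zeta x_1^k$, where $\zeta^w=1$ and $k$ is divisible by every integer up to $t^{\delta/20}$. Fix a prime $p_0\nmid w$. It splits completely in $F(\mu_N)$ when $N$ divides $|p_0|-1$, so $x\equiv1$ modulo $p_0$. Hence $\zeta=1$, and (2) follows.

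We prove (3). If a subgroup $H\subseteq U/U(\PP)$ is nontrivial at exactly $k_H$ primes, then removing these primes shows $k_H\ge\Theta\log\#H$. This gives the first claim. For the second we use Karger's contraction argument \cite{Ka}, in the form used for codes in \cite{KPS}. Start with $H=U/U(\PP)$. While $\log\#H>2k/\Theta$, choose one of these $k_H$ primes at random, and replace $H$ by the kernel of reduction. The order of $H$ is at least halved at each step. So a given class of weight at most $k$ survives with probability at least
\[ \min\prod_i\Bigl(1-\frac k{\Theta\log\#H_i}\Bigr)\ge\exp\bigl(-O(k\Theta^{-1}\log t)\bigr), \]
the minimum being over all possible chains. At most $\exp(2k/\Theta)$ classes survive, and the claim follows.

We prove (4). Fix a nonzero valuation of $z$, and let $\mathcal L$ be the set of rational primes in $[\log t,t^{\delta/10}]$ which do not divide it. Then $\sum_{\mathcal L}1/\ell\to\infty$. By the upper bound sieve, only $o(t/\log t)$ of our primes have $|p|-1$ prime to all $\ell\in\mathcal L$. If $\ell$ divides $|p|-1$ and $z\equiv u$, then $p$ splits completely in $F(\mu_\ell,(z/u)^{1/\ell})$. This field has degree $\ell(\ell-1)$ over $F$, and $\log\mathrm{rd}\ll\log\ell+h(z)$. The sum of \eqref{chebotarev} over $\ell\in\mathcal L$ is $o(t/\log t)$.
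\end{proof}

\section{Correlation Estimates}

Our aim in this section is to shorten the average in Proposition \ref{hypothesis} to one over a bounded part of $T$, at the price of a small error.

\subsection{Random Moduli}

Put
\[ \gamma=\delta/100,\qquad n=\lfloor t^{1/2-\delta/2}\rfloor. \]
All samples of primes are uniform and without replacement. Let $r$ be the product of a sample of $n$ primes of $\PP$. Let $r_1$ be the product of a sample of $\lceil1/\gamma\rceil$ primes with norm in $(t^\gamma,2t^\gamma]$. Let $m$ be a uniformly random ideal prime to $r_1$ with $|m|\asymp t^{3\gamma}$, and let $y$ be a Haar random reduced element with $|y|\asymp t^\gamma$. The constants in these two ranges are arbitrary but fixed. Our modulus is
\[ q=m\,r_1\,r, \]
and $\EE$ denotes expectation. By Proposition \ref{pool}, $U(\PP)$ is trivial modulo $q$.

Fix an admissible $W$ and a compact set $T_0\subset T$ which contains 1 and surjects onto $T/U$. For $u\in U/U(\PP)$ define
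\[ K(u)=\sup_{\tau\in T_0}\EE\,\bigl|\langle f_q(ua,y\tau),f_q(a,y)\rangle_q\bigr|, \]
and define $K^*(u)$ in the same way with $f_q^*(a,y)$ as the second argument. Both are $O(1)$ by \eqref{trivial}.

Let $\delta_0$ be the constant of Proposition \ref{expansion} below, and put $\epsilon_0=\delta_0/20$. We say $u$ is structured if there is $z\in F^\times$ with $h(z)\le n\log^3t$ such that
\[ \PP_u=\{p\in\PP: u\not\equiv z\bmod p\} \]
has at most $\epsilon_0\#\PP$ elements. Two distinct numbers of this height are congruent modulo only $O(n\log^3t)$ primes, so $z$ is unique. By Proposition \ref{pool} it is a unit. Let $D(u)=n\,\#\PP_u/\#\PP$ be the expected number of primes of $r$ in $\PP_u$. Put
\[ \|u\|=\min\{h(z)+D(u),\ n/\log t\}, \]
and put $\|u\|=n/\log t$ if $u$ is not structured.

We will often split off $l\le n/2$ of the primes of $r$, drawn from a set $\mathcal E \subseteq \PP$ with at least $\#\PP/2$ elements, and let $e$ be their product with $mr_1$. Given $s=q/e$, their law is at most $\exp(o(l))$ times that of $l$ independent uniform primes of $\mathcal E$. At the cost of a further factor $O(l)$ we may restrict to one range $|e|\asymp R$, where $R\le(2t)^lt^C$. We call this a sparse splitting of $q$.

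\subsection{The Series against Itself}

\begin{proposition}\label{self}
We have $K(u)\ll t^C\exp(-c\|u\|)$. If $h(u)\ll\log t$ and $\tau \in T_0$, then
\[ \langle f_q(ua,y\tau),f_q(a,y)\rangle_q=\frac{\#(\OO/m)^\times}{|m|}\sum_\beta\frac{|\lambda(\beta)|^2}{|\beta|}\,W(\beta y\tau/q)\,\overline{W(u\beta y/q)} \]
up to an error of mean absolute value $O(t^{-c})$.
\end{proposition}

\begin{proof}
Take a sparse splitting $q=es$ with $\mathcal E=\PP$, and let $1\le J\le l$.

First we remove the condition that $a$ be prime to $s$. Its indicator is the sum of $\mu(d)$ over the common divisors $d$ of $a$ and $s$ with fewer than $J$ prime factors. The error is at most the number of those with exactly $J$ prime factors. Fix $d$ of the latter kind, and note $f_q(da',y)=f_{q/d}(a',y/d)$. Let $e'$ be the product of $J$ of our $l$ primes, and apply \eqref{split} to $q/d=e'\cdot(q/de')$, varying only $e'$. The points lie in regions $\mathcal R(|de'|t^{-\gamma})$. By \eqref{spacing}, a cell contains $O(C^Jt^\gamma)$ of the fractions $\alpha$. Each has weight at most $J!\,(C\log t)^Jt^{-2J}$. So by Proposition \ref{cells}, the multiples of $d$ contribute $O(|d|^{-1}J!\,(C\log t)^J)$ to the mean of $|f_q|^2$. There are at most $n^J/J!$ choices of $d$. The total error is therefore
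\[ \ll(Cn\log t/t)^J\ll t^{-J/2}. \]

Now fix $d$ with fewer than $J$ prime factors, and put $s'=s/d$. The indices $\beta$ which occur lie in a box $[X]\mathcal B$, with $\mathcal B$ fixed, and satisfy $|\beta|\asymp X=R|s|t^{-\gamma}$. In terms of the Ramanujan sum $c_e$, the term belonging to $d$ is
\begin{equation}\label{ramanujan}
\frac1{|d|}\sum_{u\beta\equiv\beta'\ (s')}\frac{\lambda(\beta)\overline{\lambda(\beta')}}{|\beta\beta'|^{1/2}}\,W(\beta y\tau/q)\,\overline{W(\beta'y/q)}\ \frac{c_e(u\beta-\beta')}{|e|}.
\end{equation}

For the second statement take $J=l=1$, so that $d=1$. The terms $u\beta=\beta'$ give the main term, up to $O(t^{-\gamma})$. Otherwise $(u\beta-\beta')/s$ is nonzero of module $t^{O(1)}$, and has $t^{o(1)}$ divisors. Each value of $e$ has probability at most $t^{o(1)}/R$, so $\EE|c_e(u\beta-\beta')|\le t^{o(1)}$. Each $\beta$ is paired with $O(Rt^{-\gamma})$ values $\beta'$, and conversely. These terms contribute $O(t^{-\gamma+o(1)})$.

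For the first statement take $l=C_1J$ with $C_1$ a large constant. We separate $\beta$ from $y/q$ by Mellin inversion. It then suffices to bound the matrix
\[ M(\beta,\beta')=\EE_e\,\frac{\eta_e}{|es'|}\sum_{a\bmod es',\ (a,e)=1}\psi\Bigl(\frac{(u\beta-\beta')a}{es'}\Bigr),\qquad|\eta_e|\le1. \]
It is a direct sum of $|s'|$ blocks, one for each class modulo $s'$, each of size $O(R|d|)$. The mean of $|\lambda|^4$ is $O(\log^{15}X)$. By H\"older's inequality the bilinear form is
\[ \ll t^8\bigl(|s'|^{-1}\operatorname{tr}(MM^*)^4\bigr)^{1/8}. \]
In the trace we may weight each variable by a nonnegative Schwartz majorant of the box, with Fourier transform supported in $[X]^{-1}\mathcal B'$ for a fixed box $\mathcal B'$.

Expand the trace as an average over eight moduli $e_i$. The probability that each of their $8l$ primes from $\PP$ is repeated is at most $(Cl/\#\PP)^{4l}\le t^{-2l}$. Taking absolute values of the Ramanujan sums, any one tuple contributes $O\bigl(R|d|\,(2^l|d|t)^8\bigr)$ to the normalized trace. So these tuples contribute at most $t^{-l/2}$.

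Suppose instead that some prime occurs just once, and put $x_i=a_i/e_is'$. By Poisson summation, a nonzero term requires $x_i-x_{i+1}$ (for $i$ of one parity) and $u(x_i-x_{i+1})$ (for $i$ of the other) to lie in $\OO+[X]^{-1}\mathcal B'$. Hence $x=\sum(-1)^ix_i$ and $ux$ both lie in $\OO+[X]^{-1}\mathcal B''$, for a fixed box $\mathcal B''$, but not in $\OO$. Multiplying by $s'\prod e_i$, we find nonzero $k_1,k_2\in\OO$ of height $O(\log R)$ with $uk_1\equiv k_2$ modulo $s'$. Thus
\begin{equation}\label{event}
\begin{gathered}\text{there is $z'\in F^\times$ with $h(z')\le CJ\log t$ such that}\\ \text{$u\equiv z'$ modulo all but $CJ$ primes of $s$.}\end{gathered}
\end{equation}
Summing over the at most $n^J$ values of $d$, we conclude that $K(u)\ll t^{-J/2}+\mathrm{Prob}\,\eqref{event}$.

Choose $J=\lfloor c_1\|u\|/\log t\rfloor$ with $c_1$ small; if $J=0$ there is nothing to prove. A number $z'$ which differs from $u$ at more than $\epsilon_0\#\PP$ primes satisfies \eqref{event} with probability at most $\exp(-cn)$, and there are only $\exp(O(n/\log t))$ candidates. The only other candidate is the unit $z$ attached to a structured $u$. If $h(z)\ge\|u\|/2$, its height is too large. Otherwise $D(u)\ge\|u\|/2$, and it satisfies \eqref{event} with probability at most $\exp(-cD(u))$.
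\end{proof}

\subsection{Expansion}

We use the theorem of Bourgain and Gamburd in the following form. For each $\epsilon>0$ there is $\epsilon'>0$ such that, for large rational primes $p$, a probability measure on $SL_2(\mathbb F_p)$ which gives mass at most $p^{-\epsilon}$ to every coset of every proper subgroup acts with norm at most $p^{-\epsilon'}$ on functions of mean zero. This is the $\ell^2$-flattening lemma of \cite{BG}, stated for general measures in \cite{Bou}, together with the lower bound $(p-1)/2$ for the degree of a nontrivial representation. Symmetry is not needed, since one may convolve the measure with its reflection.

We need a version for products. The conditioning on successive coordinates is as in \cite{BGS} and \cite{Va}.

\begin{proposition}\label{expansion}
There is $0<\delta_0<1$ such that the following holds for large $t$. Let $\nu$ be a measure of mass at most 1 on a finite set $\Pi$, with a map $\Pi\to SL_2(\OO/p)$ for each $p$ in a set $\mathcal A\subseteq\PP$. Let $1 \le k\le\#\mathcal A/2$, and assume:
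\begin{enumerate}
\item[$(*)$] If $\nu(\Pi')\ge t^{-5k}$, then for all but $t^{-\gamma}\#\mathcal A$ primes $p \in \mathcal A$, the measure $\nu$ conditioned on $\Pi'$ gives mass at most $t^{-\gamma}$ to every coset of every proper subgroup of $SL_2(\OO/p)$.
\end{enumerate}
Sample $p_1,\dots,p_k$ from $\mathcal A$. Consider the largest norm with which a complex measure $\nu'$ satisfying $|\nu'|\le\nu$ acts on an irreducible representation of $\prod_iSL_2(\OO/p_i)$ of degree at least $t^{k/2}$. Its expectation is at most $t^{-6\delta_0k}$.
\end{proposition}

\begin{proof}
Write $G_i=SL_2(\OO/p_i)$. For $x\in\Pi$, let $\Pi_i(x)$ be the set of elements with the same images as $x$ in $G_1,\dots,G_{i-1}$. Call $i$ good for $x$ if the conclusion of $(*)$ holds for $\Pi_i(x)$ and $p_i$. The $x$ with $\nu(\Pi_k(x))<t^{-5k}$ have mass at most $t^{-k}$. As long as $\nu(\Pi_i(x))\ge t^{-5k}$, the index $i$ is bad with probability at most $2t^{-\gamma}$, given the earlier primes. So the $x$ with more than $k/10$ bad indices have expected mass at most $t^{-k}+4^kt^{-\gamma k/10}$.

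Divide the remaining $x$ into at most $2^k$ parts according to the set $I$ of good indices. Let $\mu$ be the image of $\nu'$ restricted to one part. By the theorem above there is a constant $j_0$ such that a convolution of $2j_0$ good conditional laws on $G_i$, or of their reflections, is everywhere at most $2/\#G_i$. Bound $|\mu|$ by the product of the conditional laws of $\nu$, and sum over the coordinates from last to first. This gives
\[ \bigl|(\mu*\mu^*)^{*j_0}(1)\bigr|\le\prod_{i\in I}\frac2{\#G_i}. \]
Take the trace in the regular representation. On a representation of degree at least $t^{k/2}$ we find $t^{k/2}\|\mu\|^{2j_0}\le2^k(2t)^{3k/10}$. The proposition follows.
\end{proof}

\subsection{The Series against its Dual}

Fix $u$ and $\tau$. Write $q=es$, using either a sparse splitting or the dense splitting $e=m$, $R=t^{3\gamma}$. Write $s=p_1\cdots p_k\,s_1$, where $s_1$ is fixed, the $p_i$ are sampled from a set $\mathcal A$, and $k\to\infty$ with $t$.

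Apply \eqref{split} to $f_q(ua,y\tau)$ and $f_q^*(a,y)$. The variables are related by $e^2(\alpha+b)(\alpha'+b')\equiv-u$ modulo $q$. This says that $e^2\alpha\alpha'\equiv-u$ modulo $e$, and that $b=g(u)\,b'$ in $\mathbb P^1(\OO/s)$, where
\[ g(Z)=\bn(-\alpha)\begin{pmatrix}0&-Z/e\\e&0\end{pmatrix}\bn(\alpha'). \]
Extend $\Phi$ and $\Phi^*$ by zero from $\OO/s$ to $\mathbb P^1(\OO/s)$. Then
\begin{multline}\label{cross}
\langle f_q(ua,y\tau),f_q^*(a,y)\rangle_q\\=\frac{\overline\omega(y)}{|e|}\sum_\alpha\Bigl\langle\Phi\bigl(\bn(\alpha)\bd(y\tau/e)\bigr),\ g(u)\,\Phi^*\bigl(\bn(\alpha')\bd(1/ye)\bigr)\Bigr\rangle.
\end{multline}

We regard each term as an edge joining a point of $\mathcal R(R_1)$ to a point of $\mathcal R(R_2)$, where $R_1=Rt^{-\gamma}$ and $R_2=Rt^\gamma$. Its weight is $|e|^{-1}$ times the probability of $(e,y)$. In the sparse case we compute this with independent primes, so that the graph does not depend on the $p_i$. By \eqref{spacing}, the edges ending in a cell of $\mathcal R(R_i)$ have total weight at most $\Lambda/R_i$, where
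\[ \Lambda\asymp1\quad\text{(dense case)},\qquad\Lambda\asymp t^\gamma\quad\text{(sparse case)}. \]
In the sparse case this holds for each modulus separately: the edges with $e$ in a set of probability $\eta$ have weight at most $\eta\Lambda/R_i$ there.

Let $t^{-k}\le\sigma\le1/2$. Put $j=\lceil4k\log t/\log(1/\sigma)\rceil$, and $\vartheta=\sigma^{c_2}$ for a small constant $c_2$. Cut each cell into $O(\vartheta^{-C})$ pieces of diameter $\vartheta$; these are the vertices. We merge edges which have the same ends and the same $(e,\alpha)$. Let $\Pi$ be the set of paths of length $2j$ which start in $\mathcal R(R_1)$. Multiply all weights by $R/\Lambda$. Let $\nu$ give a path the product of its new weights, divided by the number of starting vertices. Then $\nu$ has mass at most 1. A path has a holonomy
\[ H(Z)=g_1(Z)\,g_2(Z)^{-1}\cdots g_{2j}(Z)^{-1}\in SL_2(F[Z,Z^{-1}]). \]
We say that $z'\in\overline F^\times$ escapes if
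\[ \nu\{H(z')\,\xi'=\xi\}\le t^{-8k} \]
for all $\xi\in\mathbb P^1(\overline F)$, and all $\xi'$ of degree at most 2 over $F(z')$ and height $O(j\,h(z')+j\log R)$.

\begin{proposition}\label{criterion}
Assume the following.
\begin{enumerate}
\item $R\le t^{\delta_0k/2}$, $k\le\#\mathcal A/2$, and $j^2\log R\le t^{-\delta/2}\#\mathcal A$.
\item On paths with moduli prime to $s_1$, $H(u)$ takes at most $t^{\delta_0k}$ values modulo $s_1$.
\item Some number escapes. Every monic $Q\in F[Z]$ of degree $O(j)$ and height $O(j\log R)$, which is integral and vanishes at $u$ modulo at least $t^{-\delta/10}\#\mathcal A$ primes of $\mathcal A$, has a root that escapes.
\end{enumerate}
Then the mean absolute value of \eqref{cross}, for the weights above, is $O(\Lambda\sigma^c)$.
\end{proposition}

\begin{proof}
First we verify $(*)$ for the maps $H(u)\bmod p$. These are defined arbitrarily when $p$ divides a modulus of the path. Suppose $(*)$ fails for $\Pi'$, and take probabilities in $\Pi'$. All but $O(t^{2\gamma}j\log R)$ primes divide a modulus with probability at most $t^{-2\gamma}$. By Dickson's classification, a proper subgroup of $SL_2(\mathbb F_p)$ has a subgroup of index at most 120 with a common eigenvector over $\overline{\mathbb F}_p$. For three independent paths put
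\[ A=H_0^{-1}H_1,\qquad B=H_0^{-1}H_2,\qquad P(Z)=\det(AB-BA). \]
This determinant vanishes exactly when $A$ and $B$ have a common eigenvector. After clearing a power of $Z$, it is a polynomial of degree $O(j)$ and height $O(j\log R)$. Thus for $\gg t^{-\gamma}\#\mathcal A$ primes $p$, we have $P(u)\equiv0$ with probability $\gg t^{-3\gamma}$.

We claim that some escaping $z'$ has $P(z')=0$ with probability at least $1/t$. This is clear if $P=0$ with that probability. Otherwise, by Cauchy--Schwarz, with probability $\gg t^{-6\gamma}$ two independent polynomials $P,P'$ are nonzero and both vanish at $u$ modulo $\gg t^{-7\gamma}\#\mathcal A$ primes. Let $Q$ be their monic greatest common divisor. The resultant of $P/Q$ and $P'/Q$ is nonzero of height $O(j^2\log R)$. So $Q$ is integral and vanishes at $u$ modulo all but $O(j^2\log R)$ of these primes. By (1) and (3), $Q$ has an escaping root. Fix a suitable $P'$, and choose the most frequent of its $O(j)$ roots. This proves the claim.

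If $A(z')$ is scalar with probability at least $1/2t$, take $\xi'=0$. Otherwise fix suitable $H_0,H_1$ with $A(z')$ not scalar, and take for $\xi'$ one of its at most two fixed points. Either way $H(z')\xi'$ takes one value with probability at least $1/4t$. Since $\nu(\Pi')\ge t^{-5k}$, this contradicts escape. So $(*)$ holds.

Now we bound \eqref{cross}. The functions on $\mathbb P^1(\OO/p_i)$ are the sum of the trivial and the Steinberg representation. Consider the part of $\Phi$ which is trivial at half or more of the $p_i$. Averaging $b$ modulo a product $d$ of $\lceil k/2\rceil$ of these primes retains only the terms with $d\mid\beta$. For those terms the divisor bound shows that \eqref{rankin} is $O(4^kt^{3-k/2})$. There are at most $2^k$ choices of $d$. By the proof of Proposition \ref{cells}, this part contributes $O(\Lambda t^{-k/8})$.

On the rest, replace $\Phi$ and $\Phi^*$ by constants on each vertex, with error $O(\Lambda\vartheta)$. What remains is $O(\Lambda\vartheta^{-C}\|\mathcal K\|)$. Here $\mathcal K$ is the adjacency operator in which an edge acts by $g(u)$, times its new weight, times a number of absolute value at most 1 which is zero unless $e$ is prime to $s$. There are at most $t^{\delta_0k}$ vertices. Split $(\mathcal K\mathcal K^*)^j$ according to the two ends of the path and the value of $H(u)$ modulo $s_1$. Proposition \ref{expansion} gives
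\[ \EE\,\|\mathcal K\|^{2j}\le t^{3\delta_0k}\cdot t^{\delta_0k}\cdot t^{-6\delta_0k}. \]
Hence $\EE\|\mathcal K\|\le\sigma^{\delta_0/5}$, which suffices when $c_2$ is small.
\end{proof}

To prove that $z'$ escapes we lift the graph. A lifted vertex is a vertex together with a point of $\mathbb P^1(\overline F)$. An edge joins the points $\xi$ and $\xi'$ when $\xi=g(z')\xi'$, that is, when
\begin{equation}\label{lift}
(e\xi+e\alpha)(e\xi'+e\alpha')=-z'.
\end{equation}
We need only keep the points met along the paths in question. Suppose that each lifted edge can be assigned to one of its ends, so that
\begin{equation}\label{schur}
\begin{gathered}\text{the edges assigned to any lifted vertex over $\mathcal R(R_i)$}\\ \text{have original weight at most $\sigma^2\Lambda/4R_i$.}\end{gathered}
\end{equation}
Then the lifted adjacency operator is a sum of two operators, each of norm at most $\sigma/2$ by Schur's test. As $\sigma^{2j}\le t^{-8k}$, the number $z'$ escapes.

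\begin{proposition}\label{dual}
We have $K^*(u)\ll t^C\exp(-c\|u\|)$. If $h(u)\ll\log t$, then $K^*(u)\ll\exp(-c\,h(u))+t^{-c}$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{criterion} four times. Let $c_3$ be a small constant. Rare values of $r$ are handled by \eqref{trivial}.

\emph{Unstructured units.} Take $\mathcal A=\mathcal E=\PP$, $l=\lfloor c_3n\rfloor$, $k=n-l$, $s_1=1$, and $\sigma=\exp(-c_4l)$ with $c_4$ small. Then $j\ll\log t$, and (1) and (2) hold. We show that every $z'$ of degree $O(\log t)$ and height $O(k\log^2t)$ escapes.

Say that $p$ separates if $z'\not\equiv u$ at some place above $p$. At least a proportion $\epsilon_0$ of $\mathcal E$ separates. For $z'\in F$ this holds because $u$ is not structured. For $z'\notin F$ it holds because a prime which does not separate divides the difference of two conjugates of $z'$. The moduli $e$ with fewer than $\epsilon_0l/2$ separating primes have probability at most $\exp(-cl)$; assign their edges to either end.

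If $\xi'=\infty$ then $\alpha=-\xi$, which determines $e$; assign the edge to $\xi$. Treat $\xi=\infty$ in the same way. Otherwise compare \eqref{lift} with $e^2\alpha\alpha'\equiv-u$. Above each separating prime of $e$, one of $\xi,\xi'$ is not integral. Assign the edge to an end which is not integral above at least $\epsilon_0l/4$ of these primes. All points on our paths have degree $O(\log t)$ and height $O(k\log^3t)$, so each fails to be integral above only $O(k\log^4t)$ primes. Thus the moduli assigned in these last two ways to a given point have probability at most $t^{-cl}$. This proves \eqref{schur}, and $K^*(u)\ll\exp(-cn)$.

\emph{Many exceptional primes.} Let $u$ be structured, with unit $z$, and suppose $D(u)\ge C_2(h(z)+\log t)$ for a large constant $C_2$. Outside an event of probability $O(\exp(-cD(u)))$, the number $k$ of primes of $r$ in $\PP_u$ lies between $D(u)/2$ and $2D(u)$. Condition on $k$. Take $\mathcal A=\PP_u$, $\mathcal E=\PP-\PP_u$, $l=\lfloor c_3k\rfloor$ and $\sigma=\exp(-c_4l)$. Then $j \ll \log t$ and $\#\mathcal A\ge kt^{1/2}$, so (1) holds.

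A polynomial $Q$ as in (3) has a root $z'\ne0,z$, since $u\not\equiv z$ on $\mathcal A$. As $u\equiv z$ on $\mathcal E$, almost all primes of $\mathcal E$ separate for $z'$. The same is true for $2z$. So these numbers escape by the argument above.

It remains to check (2). Modulo $s_1$ we have $H(u)\equiv H(z)$. Since $e^2\alpha\alpha'\equiv-z$ modulo $e/mr_1$, the entries of $g(z)$ have denominator dividing $mr_1$. To a cell with $\theta$-coordinate near $\theta_0$ attach the matrix $\bn(-\theta_0)\bd([R]^{-1})$. In the bases given by these matrices at its two ends, $g(z)$ and its inverse have entries $t^{O(1)}\exp(O(h(z)))$ at every place of $S$. The changes of basis cancel along a path. Hence the entries of $H(z)$ have height
\[ \ll\log R+j\,(h(z)+\log t). \]
This gives (2), if first $c_3$ is small and then $C_2$ is large. We obtain $K^*(u)\ll t^C\exp(-cD(u))$.

\emph{Large height.} For the other structured $u$ we have $\|u\|\ll h(z)+\log t$, and we may assume $h(z)/\log t$ is large. Outside an event of probability $\exp(-cn)$, at most $2\epsilon_0n$ primes of $r$ lie in $\PP_u$. Let $s_1$ be their product. Take $\mathcal A=\mathcal E=\PP-\PP_u$,
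\[ l=\lfloor c_3\min\{h(z),n\}/\log t\rfloor,\qquad\sigma=t^{-l/5}, \]
and let the $p_i$ be all the remaining primes of $r$. Condition (1) holds as $n^2\le t^{1-\delta}$, and (2) holds as $|s_1|^3\le t^{\delta_0k}$. For $Q$ as in (3), the number $Q(z)$ has height $O(n^2\log^4t)$ and too many prime factors, so it is zero. We must show that $z$ escapes.

As $z$ is a unit, there is an infinite place $v$ with $|z|_v\le\exp(-c\,h(z))$. Extend it to $\overline F$. By \eqref{lift}, either
\[ |\xi+\alpha|_v\le|z|_v^{1/2}\,|y/e|_v\qquad\text{or}\qquad|\xi'+\alpha'|_v\le|z|_v^{1/2}\,|1/ye|_v. \]
Assign the edge accordingly. The fractions assigned to a lifted vertex then lie in a box of volume $O(|z|_v^{1/2}/R_i)$. By \eqref{spacing} there are $O(1)$ of them. Each determines $e$, and a value of $e$ has probability at most $l!/(\#\mathcal E)^l\le t^{-l/2}$. So \eqref{schur} holds, and the first statement is proved.

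\emph{Small height.} Let $u=z$ with $h(z)\ll\log t$; we may assume $h(z)$ exceeds a large constant. Use the dense splitting, with $\mathcal A=\PP$, $k=n$ and $s_1=r_1$. Assign the edges as in the last case. By \eqref{spacing}, those assigned to a lifted vertex have weight $O(|z|_v^{1/2}/R_i+R^{-2})$. So \eqref{schur} holds with $\sigma=C(|z|_v^{1/4}+t^{-\gamma})$. Here $j\ll n\log t$, and (1)--(3) hold as before. Since $\Lambda\ll1$, the second statement follows.
\end{proof}

\subsection{An Approximate Functional Equation}

Fix a nonzero admissible $W_0$ with $W_0(y)\ge0$. For $L\ge1$ put
\[ T_L=\{\tau\in T: \bigl|\log|\tau_v|_v\bigr|\le L\text{ for all }v\},\qquad W_L=\mathrm{vol}(T_L)^{-1/2}\int_{T_L}\bd(\tau)W_0\,d\tau. \]
Then $W_L$ is admissible, and $\|W_L\|\gg1$ by positivity.

\begin{proposition}\label{approximate}
Given $r$ and $r_1$, let $\nu$ be a measure on triples $(q,a,y)$ with $q=mr_1r$, $|m|\asymp t^{3\gamma}$, $a\in(\OO/q)^\times$ and $y$ reduced, $|y|\asymp t^\gamma$. Assume that its density depends only on $q$ and $|y|$ and is $O(t^{-3\gamma}|q|^{-1})$. Then for $W=W_L$,
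\[ \EE\,\Bigl|\int f_q\,\overline{(f_q-f_q^*)}\,d\nu\Bigr|\le\frac CL+o(1), \]
where $C$ is independent of $L$.
\end{proposition}

\begin{proof}
By \eqref{trivial} we may discard the $m$ which are not prime to $r_1$. Form $K$ and $K^*$ with $W_0$. We claim that the sum of $K(u)+K^*(u)$, over the classes not represented by a unit of height at most $C_3\log t$, is $o(1)$ for a large constant $C_3$. We use the bound $t^C\exp(-c\|u\|)$ and Proposition \ref{pool}.

The classes with $\|u\|=n/\log t$ number at most $\exp(O(t^{1/2-\delta}))$, so they are negligible. The other classes are structured, and there are $t^{O(1)}$ choices for the unit $z$. If $D(u)>0$ then $D(u)\ge t^{\delta/4}$, and for given $z$ there are $\exp(O(Dt^{-\delta/4}))$ classes with $D(u)\le D$. These are also negligible. If $D(u)=0$, then $u$ is the class of $z$. Since the number of units of height at most $H$ is polynomial in $H$, the claim follows.

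For the remaining $(\log t)^{O(1)}$ classes we have $K(u)+K^*(u)\ll\exp(-c\,h(u))+t^{-c}$, because the main term in Proposition \ref{self} vanishes once $h(u)$ is large.

Still with $W_0$, put $I(\tau)=\int f_q(a,y\tau)\overline{(f_q-f_q^*)(a,y)}\,d\nu$. The measure $\nu$ is $T$-invariant on triples taken modulo $\OO^\times$. So $\int_{T/U(\PP)}I=0$ by Proposition \ref{hypothesis}, while the integral in the statement is
\[ \int_TI(\tau)\,\frac{\mathrm{vol}(T_L\cap\tau T_L)}{\mathrm{vol}(T_L)}\,d\tau. \]
The fraction lies in $[0,1]$, and its support injects into $T/U(\PP)$ for large $t$. It is $1+O((1+h(u))/L)$ on $u^{-1}T_0$, where $\EE|I|\ll K(u)+K^*(u)$. Subtract the two integrals.
\end{proof}

\section{Level Lowering}

Proposition \ref{approximate} will show that $\varphi$ is close to an automorphic function of level $r_1r$. In this section we make this precise and then remove $r_1$ and $r$.

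\subsection{Poincar\'e Series}

Let $\Gamma=GL_2(\OO)$ and let $Z_G$ be the center of $G$. Give $\Gamma Z_G\backslash G$ volume 1, and put $\Omega=B(\OO)Z_G\backslash G$. In the coordinates $g=\bn(\theta)\bd(y)\overline\bn(\zeta)$, Haar measure is a multiple of $|y|^{-1}d\theta\,d^\times y\,d\zeta$. Define
\[ \Psi_X(g)=X^{-1}\,V(X|y|)\,\Xi(\zeta). \]
Here $V\ge0$ is smooth with compact support in $(0,\infty)$. The function $\Xi\ge0$ has integral 1. It is a multiple of the indicator of a fixed small ball at the finite places, and a fixed smooth bump rescaled to radius $\epsilon$ at the infinite places. We normalize $V$ so that $\int_\Omega\Psi_X=1$. Then $\int_\Omega|\varphi_W|^2\Psi_X\to\|W\|^2$ as $X\to\infty$.

For a cusp $x\in\mathbb P^1(F)$ choose $\gamma_x\in\Gamma$ with $\gamma_xx=\infty$. For squarefree $s$ and $b\in\mathbb P^1(\OO/s)$, put
\[ (A_s\varphi)(g,b)=\#\mathbb P^1(\OO/s)\sum_{x\equiv b}\varphi(\gamma_xg)\,\Psi_X(\gamma_xg),\qquad E_{s,X}=A_s1. \]
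Norms are taken on the probability space $\Gamma Z_G\backslash(G\times\mathbb P^1(\OO/s))$. Averaging $A_s\varphi$ over the coordinate $b\bmod p$ gives $A_{s/p}\varphi$. For any $B(\OO)$-invariant function $\phi$ with unitary central character, Cauchy--Schwarz and unfolding give
\begin{equation}\label{bessel}
\|A_s\phi\|^2\le\int_\Omega|\phi(g)|^2\,E_{s,X}(g,\infty)\,\Psi_X(g)\,dg.
\end{equation}
Let $\hgt(g)$ be the maximum of $|\det g|/\|(c,d)g\|^2$ over coprime $c,d\in\OO$, where $\|\cdot\|$ is the product of the standard local norms.

\begin{proposition}\label{counting}
\begin{enumerate}
\item $E_{s,X}(g,\infty)\le\prod_{p\mid s}(1+|p|^{-1})\cdot E_{1,X/|s|}(\bd(s)g)$.
\item $E_{1,X}\ll1$, with a constant independent of $\epsilon$ once $X$ is large.
\item If $\hgt(g)\le X$, then $E_{s,X}(g,b)=1+O_\epsilon\bigl(|s|^2(\hgt(g)/X)^{1/2}\log X\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
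Let $(c,d)$ be the bottom row of $\gamma_x$, and put $(\xi_1,\xi_2)=(c,d)g$. Then $\gamma_xg$ has $|y|=|\det g|/|\xi_2|^2$ and $\zeta=\xi_1/\xi_2$. For (1) use the injection $(c,d)\mapsto(c/s,d)$. For (2), two cusps which contribute have $|\zeta-\zeta'|\gg1/X$, so there are $O(1+X\,\mathrm{vol}(\mathrm{supp}\,\Xi))$ of them.

For (3), scale $g$ so that $|\det g|=1/X$. By a partition of unity for $\OO^\times$, the sum over $x$ is $X^{-1}$ times the sum of a fixed function in $C_c^\infty(F_S^2-\{0\})$ over the vectors $(c,d)g$, with $(c,d)$ primitive and on a given line modulo $s$. For an $\OO$-lattice in $F_S^2$ with shortest vector of norm $l_1$, the sum of such a function differs from its integral divided by the covolume by $O(1/l_1)$; one sees this in a reduced basis. The vectors divisible by an ideal $a$ have norm at least $|a|(X\hgt(g))^{-1/2}$. So M\"obius inversion gives a total error $O((X\hgt(g))^{1/2}\log X)$. The main term of $E_{s,X}$ does not depend on $g$, $b$ or $X$. It equals 1 because $E_{s,X}$ is bounded for fixed $s$ and has mean 1.
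\end{proof}

The main term in (3) is useless very high in the cusp. We show that $\varphi$ has little mass there, by a variant of the Tur\'an--Kubilius argument.

\begin{proposition}\label{cusp}
Let $M=X/|s|\to\infty$ and $\sum_{p\mid s}|p|^{-1}\to0$. For small $\kappa>0$, let $\Omega_s\subset\Omega$ be the set where $\hgt(\bd(s)g)\ge M^{1-\kappa}$. Then for every smooth $W$,
\[ \int_{\Omega_s}|\varphi_W|^2\,\Psi_X\le\frac{C\,\|W\|^2}{\log(1/\kappa)}+o(1),\qquad\|A_s\varphi_W\|^2\le\|W\|^2+o(1), \]
where $C$ depends only on $\rho$.
\end{proposition}

\begin{proof}
By Burnside's theorem the character of $\rho$ has a zero, so the primes with $\lambda(p)=0$ have positive density. Take those with $p\nmid s$ and $M^{2\kappa}\le|p|\le M^{1/10}$; then $\sum1/|p|\gg\log(1/\kappa)$. If $p$ divides $\beta$ exactly once, then $\lambda(\beta)=0$. Expand the indicator of this condition in additive characters modulo $p^2$, sum over $p$, and isolate the constant terms. We obtain
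\[ \varphi(g)=\sum_\eta c_\eta\,\varphi(\bn(\eta)g),\qquad\sum_\eta|c_\eta|^2\ll\frac1{\log(1/\kappa)}, \]
where $\eta$ runs over the nonzero elements of the groups $p^{-2}\OO/\OO$.

Fix $y$ and $\zeta$ in the support of $\Psi_X$, and let $\mathcal B\subset F_S/\OO$ be the slice of $\Omega_s$. If $\theta\in\mathcal B$, there is a fraction $d/c$ with
\[ |c|\prod_v\max\bigl\{1,\ |s\theta+d/c|_v/|sy|_v\bigr\}\ll M^{\kappa/2}. \]
Suppose $\theta+\eta-\eta'$ also lies in $\mathcal B$, with fraction $d'/c'$. Then $s(\eta-\eta')+d'/c'-d/c$ has module $O(M^{\kappa-1})$ and a denominator of module $O(M^{\kappa+2/5})$, so it is zero. As $|cc'|\ll M^\kappa$, this forces $\eta=\eta'$. Thus the sets $\mathcal B+\eta$ are disjoint, and
\[ \int_{\mathcal B}|\varphi|^2\le\sum_\eta|c_\eta|^2\cdot\sum_\eta\int_{\mathcal B+\eta}|\varphi|^2\ll\frac1{\log(1/\kappa)}\int_{F_S/\OO}|\varphi|^2. \]
This is the first bound. The second follows from \eqref{bessel} and Proposition \ref{counting} on letting $\kappa\to0$.
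\end{proof}

Put $X^*=Xt^{2\gamma}$, and define $A_s^*$ with the weight $\Psi_{X^*}(g\bw^{-1})$ in place of $\Psi_X(g)$. The right translate of $A_s^*\varphi$ by $\bw$ is $A_s\varphi^*$, formed with $X^*$. So the preceding results apply to $A_s^*$ also. From now on
\[ W=W_L/\|W_L\|,\qquad\FF_s=\tfrac12(A_s\varphi+A_s^*\varphi). \]

\subsection{The Form of Large Level}

\begin{proposition}\label{large}
Let $X\asymp|r_1r|\,t^{2\gamma}$. Then
\[ \EE\,\|\FF_{r_1r}\|^2\ge1-O(1/L)-O_L(\epsilon)-o(1). \]
\end{proposition}

\begin{proof}
Put $s=r_1r$. We have $\|\FF_s\|^2\ge\mathrm{Re}\langle A_s\varphi,A_s^*\varphi\rangle$. This inner product is an integral of a sum over pairs of cusps which are congruent modulo $s$. The two cusps are distinct, since the two weights have disjoint supports. Unfold so that they are $\infty$ and $a/q$, where $s\mid q$, and write
\[ g=\bm(a,q)\,\bd(y)\,\bn(\zeta')\,\overline\bn(\zeta). \]
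By \eqref{bruhat}, the weights force $\zeta$ and $\zeta'$ to be $O(\epsilon)$ at infinity, and so small at the finite places that they act trivially. By \eqref{trivial} we may set them equal to zero inside $\varphi$ and $V$, with error $O_L(\epsilon)$. This gives
\[ \langle A_s\varphi,A_s^*\varphi\rangle=\int f_q\,\overline{f_q^*}\,d\nu+O_L(\epsilon), \]
where the density of $\nu$ is a constant multiple of
\[ \frac{\#\mathbb P^1(\OO/s)}{XX^*}\ V\bigl(X|y/q|\bigr)\,V\bigl(X^*/|qy|\bigr). \]
This measure is as in Proposition \ref{approximate}, and it does not depend on $\epsilon$. By the mean value of Euler's function, its mass has the same limit as for $s=1$. That limit is 1, as one sees by replacing $\varphi$ with 1 and using Proposition \ref{counting}. Proposition \ref{self} with $u=\tau=1$ now gives $\EE\int|f_q|^2d\nu=1+o(1)$. We conclude by Proposition \ref{approximate}.
\end{proof}

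\subsection{Removing the Auxiliary Primes}

The next argument uses the orthogonal decomposition of a function on a product space, as in the Efron--Stein inequality \cite{ES}.

\begin{proposition}\label{lowering}
Let $s$ be squarefree, and let $\mathcal C$ be a set of primes not dividing $s$ with norms in $(P,2P]$, where $P \to \infty$. Let $\mathfrak r^+$ be the product of a sample of $k=o(\#\mathcal C)$ primes of $\mathcal C$, and let $\mathfrak r$ be the product of the first $k-1$. Let $X$ be either constant, or a constant times $2^{\lfloor\log_2|\mathfrak r^+|\rfloor}$. Assume that, uniformly, $X/|s\mathfrak r^+|\to\infty$ and $\sum_{p\mid s\mathf r^+}|p|^{-1}\to0$. Then for small $\kappa$,
\[ 1-\EE\|\FF_s\|^2\le\frac C\kappa\bigl(1-\EE\|\FF_{s\mathfrak r}\|^2\bigr)+\frac C{\log(1/\kappa)}+o(1), \]
where $C$ is independent of $\kappa$, $L$ and $\epsilon$.
\end{proposition}

\begin{proof}
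For $a$ prime to $s$, let $H_a$ be the part of $\FF_{sa}$ which has mean zero in each coordinate $p\mid a$. Then $\FF_{s\mathfrak r^+}$ is the orthogonal sum of the $H_a$ for $a\mid\mathfrak r^+$. Let $k(a)$ be the number of primes of $a$. The last prime of the sample divides $a$ with probability $k(a)/k$, so
\[ \EE\sum_{a\mid\mathfrak r^+}\frac{k(a)}k\,\|H_a\|^2=\EE\|\FF_{s\mathfrak r^+}\|^2-\EE\|\FF_{s\mathfrak r}\|^2\le1+o(1)-\EE\|\FF_{s\mathfrak r}\|^2 \]
by Proposition \ref{cusp}. This accounts for the $a$ with $k(a)>\kappa k/20$.

The other $a$ satisfy $|a|\le M^{\kappa/10}$, where $M=X/|s|$. We treat the operator $A$, the case of $A^*$ being the same. By \eqref{bessel} and Propositions \ref{counting} and \ref{cusp}, we may set $\varphi=0$ on $\Omega_s$ at a cost $O(1/\log(1/\kappa))+o(1)$. We claim that then
\begin{equation}\label{sieve}
\sum_{|a|\le M^{\kappa/10}}\|H_a\|^2\ll1.
\end{equation}
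Fix a point $(g,b)$ at level $s$. We may assume $b=\infty$ and $\hgt(\bd(s)g)<M^{1-\kappa}$. The cusps which occur inject into those for $\bd(s)g$ at scale $M$, with comparable weights. By Proposition \ref{counting}, the latter are equidistributed modulo the least common multiple of any two of our $a$, with relative error $O(M^{-\kappa/10}\log M)$. Restricting to $|a|\le M^{\kappa/20}$ improves this to $O(M^{-3\kappa/10}\log M)$. So for functions $h_a$ on $\mathbb P^1(\OO/a)$ with mean zero in each coordinate, the weighted sum of $|\sum_{|a|\le M^{\kappa/20}}h_a(x)|^2$ over the cusps is $O(\sum\|h_a\|^2)$. By duality and integration over $(g,b)$ we obtain \eqref{sieve} in this smaller range. Only that range is needed: replace the threshold $\kappa k/20$ above by $\kappa k/40$.

Finally we average over the sample. Given that $p\mid\mathfrak r^+$, the law of $\mathfrak r^+/p$ is at most twice that of $\mathfrak r$, and $|\mathfrak r^+/p|$ determines $X$ up to $O(1)$ choices. Hence
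\[ \sum_{X_0}\max_{p}\ \mathrm{Prob}\,(p\mid\mathfrak r^+,\ X=X_0)\ll k/\#\mathcal C=o(1). \]
So the divisors $a\ne1$ of $\mathfrak r^+$ with $|a|\le M^{\kappa/20}$ contribute $o(1)$. The remaining term is $H_1=\FF_s$.
\end{proof}

\begin{proposition}\label{levelone}
Fix $V$ and $\eta>0$. If $L$ is large, and then $\epsilon$ is small, there are arbitrarily large $X$ with $\|\FF_1\|^2\ge1-\eta$.
\end{proposition}

\begin{proof}
Add one prime to each of our two samples, to form $r^+$ and $r_1^+$. Put
\[ X=2^{\lfloor\log_2|r^+|\rfloor}\ t^{\gamma\lceil1/\gamma\rceil+2\gamma-1}. \]
Then $X\asymp|r_1r|t^{2\gamma}$, while $X/|r_1^+r|$ and $X/|r^+|$ are both $\gg t^\gamma$. Start from Proposition \ref{large}. Apply Proposition \ref{lowering} with $s=r$ and $\mathfrak r=r_1$, for each fixed $r^+$, and average over $r^+$. Then apply it with $s=1$ and $\mathfrak r=r$. The value of $\kappa$ for the second application is chosen first, then that for the first, then $L$, then $\epsilon$.
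\end{proof}

\section{Icosahedral Galois Representations}

It remains to extract an automorphic representation from Proposition \ref{levelone}. We show that $\FF_1$ is nearly a Hecke eigenfunction, and that its spectral measure does not escape to infinity.

\subsection{Modularity Results}

\begin{proof}[Proof of Theorem A]
Fix a finite set of primes outside $S$. Choose weights $V_0$ and $V$ such that $V$ is positive on the support of $V_0$ and on its dilates by $|p|^{\pm1}$, for these $p$. Below, ``small'' means as small as we wish for a suitable choice of $\eta$, $L$, $\epsilon$ and $X$ in Proposition \ref{levelone}.

Put $\FF=A_1\varphi$. It is an element of $L^2(\Gamma Z_G\backslash G,\omega)$, that is, a square integrable automorphic function unramified outside $S$. Its level at the finite places of $S$ is independent of all our choices. By Proposition \ref{cusp}, both $A_1\varphi$ and $A_1^*\varphi$ have norm at most $1+o(1)$. So $1-\|\FF\|$ and $\|\FF-A_1^*\varphi\|$ are small.

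First we find the Hecke eigenvalues. By Proposition \ref{cusp}, $\FF$ has small mass where $\hgt(g)\ge X^{1-\kappa}$, for small $\kappa$. The function $E_{1,X}$ is bounded there and is $1+o(1)$ elsewhere. Therefore
\[ \int_\Omega|\varphi-\FF|^2\,\Psi_X=\int_\Omega|\varphi|^2\,\Psi_X-2\|\FF\|^2+\int|\FF|^2E_{1,X} \]
is small. The Hecke operator $T_p$ is a sum of left translations by upper triangular matrices, which preserve $\zeta$ and multiply $|y|$ by $|p|^{\pm1}$. The series $\varphi$ is an eigenfunction, with the eigenvalue $\lambda_p$ of $\pi_p$. So $|(T_p-\lambda_p)\FF|^2$ has small integral over $\Omega$ against the weight formed with $V_0$. Folding this integral and arguing as before, we find that $\|(T_p-\lambda_p)\FF\|$ is small for each of our primes.

Next we control the infinite places. For $B>0$ let $Q_B$ be the spectral projection, for the right action of $\bn(F_\infty)$, onto the characters $\psi(xy)$ with $|y|\le B$. There is $B$, independent of all our choices, such that
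\[ \|W'-Q_BW'\|\le1/100\qquad\text{for $W'=W$ and $W'=\bw W$.} \]
Indeed $Q_B$ commutes with $\bd(T)$, and $W_0(y)$ and $(\bw W_0)(y)$ decay exponentially along $T$. For each $W'$ choose a Schwartz function on $\bn(F_\infty)$ whose Fourier transform takes values in $[0,1]$ and is supported in $|y|\le B$, and which moves $W'$ by at most $1/50$.

Right translation by $\bn(x)$ replaces $\zeta$ by $\zeta/(1+\zeta x)$ and $y$ by $y/(1+\zeta x)^2$. For fixed $x$ this changes $\Psi_X$ by $O(\epsilon)$ times a weight of the same kind. So by \eqref{bessel}, $A_1\varphi_{W'}$ is moved by at most $1/20$ under convolution with our function, once $\epsilon$ is small and $X$ is large. The same holds with $X^*$. Since $\bw\FF$ is close to $A_1\varphi^*$, both $\FF$ and $\bw\FF$ are within $1/10$ of the image of $Q_B$. Hence
\begin{equation}\label{tight}
\|Q_B\,\bw\,Q_B\,\FF\|\ge1/2.
\end{equation}

Let $\pi'$ be an infinite dimensional representation in the automorphic spectrum, and write $\gamma(s,\cdot)$ for the local gamma factor. The local functional equation and Plancherel's theorem give, in the Kirillov model of $\pi'_\infty$,
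\[ \bigl\||y|^{-1/4}\,\bw W'\bigr\|\le\sup_\chi\bigl|\gamma(3/4,\pi'_\infty\otimes\chi)\bigr|\cdot\bigl\||y|^{1/4}\,W'\bigr\|, \]
where $\chi$ runs over the unitary characters of $F_\infty^\times$. So the norm of $Q_B\bw Q_B$ on $\pi'$ is at most $B^{1/2}$ times this supremum. The exponents of $\pi'_\infty$ have real part at most $7/64<1/4$ by \cite{BB}. By Stirling's formula, the gamma factor is therefore bounded by a constant times the analytic conductor of $\pi'_\infty\otimes\chi$ to the power $-1/4$. As the central character is fixed, this tends to zero uniformly in $\chi$ when the infinitesimal character of $\pi'_\infty$ tends to infinity.

By \eqref{tight}, the projection of $\FF$ onto a fixed part of the spectrum, of bounded level and bounded infinitesimal character, has norm at least $1/5$. This part consists of finitely many discrete representations and a compact family of Eisenstein series. The spectral theorem provides members of it whose Hecke eigenvalues are as close as we wish to $\lambda_p$, at any finite set of primes. By compactness some member $\pi'$ has $\pi'_p\simeq\pi_p$ for all $p\notin S$.

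As $\pi_p$ is tempered, $\pi'$ is not one dimensional. As $L(s,\rho\otimes\overline\rho)$ has a simple pole at $s=1$, it is not Eisenstein. So it is cuspidal, and it corresponds to $\rho$ at every place by \cite[Proposition 4.1]{Ge}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem B]
For Galois representations, (1) is Theorem A. An irreducible representation of the Weil group is either induced or a twist of a Galois representation \cite[(2.2.3)]{Ta}, and the induced case is in \cite[\S12]{JL}.

For (2) we argue as in \cite{Ki2}. The two projective representations of $A_5$ of degree two lift to representations $\rho,\rho'$ of $G_F$ by Tate's theorem, and these are modular by (1). Each irreducible representation in question is a twist of one of
\[ 1,\ \ \rho,\ \ \rho',\ \ \mathrm{Sym}^2\rho,\ \ \mathrm{Sym}^2\rho',\ \ \rho\otimes\rho',\ \ \mathrm{Sym}^3\rho,\ \ \mathrm{Sym}^4\rho,\ \ \rho'\otimes\mathrm{Sym}^2\rho. \]
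These are automorphic by \cite{GJ}, \cite{Ra}, \cite{KS} and \cite{Ki}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} V.~Blomer and F.~Brumley. On the Ramanujan conjecture over number fields. {\em Ann. of Math.}, 174, 2011.

\bibitem{Bo} A.~Booker. Poles of Artin $L$-functions and the strong Artin conjecture. {\em Ann. of Math.}, 158, 2003.

\bibitem{BK} A.~Booker and M.~Krishnamurthy. A strengthening of the $GL(2)$ converse theorem. {\em Compos. Math.}, 147, 2011.

\bibitem{Bou} J.~Bourgain. A modular Szemer\'edi--Trotter theorem for hyperbolas. {\em C. R. Math. Acad. Sci. Paris}, 350, 2012.

\bibitem{BG} J.~Bourgain and A.~Gamburd. Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$. {\em Ann. of Math.}, 167, 2008.

\bibitem{BGS} J.~Bourgain, A.~Gamburd, and P.~Sarnak. Affine linear sieve, expanders, and sum-product. {\em Invent. Math.}, 179, 2010.

\bibitem{Bu} J.~Buhler. {\em Icosahedral Galois representations}. Lecture Notes in Math. 654, 1978.

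\bibitem{BDST} K.~Buzzard, M.~Dickinson, N.~Shepherd-Barron, and R.~Taylor. On icosahedral Artin representations. {\em Duke Math. J.}, 109, 2001.

\bibitem{Un} {\em A converse theorem for $GL(2)$ with unramified twists}. arXiv:2612.25674, 2026.

\bibitem{ES} B.~Efron and C.~Stein. The jackknife estimate of variance. {\em Ann. Statist.}, 9, 1981.

\bibitem{Fr} J.~Friedlander. Shifted primes without large prime factors. In {\em Number theory and applications (Banff, 1988)}. Kluwer, 1989.

\bibitem{Ge} S.~Gelbart. Three lectures on the modularity of $\overline\rho_{E,3}$ and the Langlands reciprocity conjecture. In {\em Modular forms and Fermat's last theorem}. Springer, 1997.

\bibitem{GJ} S.~Gelbart and H.~Jacquet. A relation between automorphic representations of $GL(2)$ and $GL(3)$. {\em Ann. Sci. \'Ecole Norm. Sup.}, 11, 1978.

\bibitem{Go} E.~H.~Goins. On the modularity of wildly ramified Galois representations. arXiv preprint, 2004.

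\bibitem{JL} H.~Jacquet and R.~Langlands. {\em Automorphic forms on $GL(2)$}. Lecture Notes in Math. 114, 1970.

\bibitem{Ka} D.~Karger. Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm. In {\em Proc. SODA}, 1993.

\bibitem{KPS} S.~Khanna, A.~Putterman, and M.~Sudan. Code sparsification and its applications. In {\em Proc. SODA}, 2024.

\bibitem{KW} C.~Khare and J.-P.~Wintenberger. Serre's modularity conjecture, I and II. {\em Invent. Math.}, 178, 2009.

\bibitem{Ki} H.~Kim. Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$. {\em J. Amer. Math. Soc.}, 16, 2003.

\bibitem{Ki2} H.~Kim. An example of non-normal quintic automorphic induction and modularity of symmetric powers of cusp forms of icosahedral type. {\em Invent. Math.}, 156, 2004.

\bibitem{KS} H.~Kim and F.~Shahidi. Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$. {\em Ann. of Math.}, 155, 2002.

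\bibitem{La} R.~Langlands. {\em Base change for $GL(2)$}. Ann. of Math. Studies 96, 1980.

\bibitem{Liu} B.~Liu. Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications. arXiv:2612.28560, 2026.

\bibitem{LRS} W.~Luo, Z.~Rudnick, and P.~Sarnak. On the generalized Ramanujan conjecture for $GL(n)$. {\em Proc. Sympos. Pure Math.}, 66, part 2, 1999.

\bibitem{PS} V.~Pilloni and B.~Stroh. Surconvergence, ramification et modularit\'e. {\em Ast\'erisque}, 382, 2016.

\bibitem{Po} C.~Pomerance. Popular values of Euler's function. {\em Mathematika}, 27, 1980.

\bibitem{Ra} D.~Ramakrishnan. Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$. {\em Ann. of Math.}, 152, 2000.

\bibitem{Ro} D.~Rohrlich. Nonvanishing of $L$-functions for $GL(2)$. {\em Invent. Math.}, 97, 1989.

\bibitem{Se} J.-P.~Serre. Quelques applications du th\'eor\`eme de densit\'e de Chebotarev. {\em Publ. Math. IH\'ES}, 54, 1981.

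\bibitem{Ta} J.~Tate. Number theoretic background. {\em Proc. Sympos. Pure Math.}, 33, part 2, 1979.

\bibitem{Tu} J.~Tunnell. Artin's conjecture for representations of octahedral type. {\em Bull. Amer. Math. Soc.}, 5, 1981.

\bibitem{Va} P.~Varj\'u. Expansion in $SL_d(\mathcal O_K/I)$, $I$ square-free. {\em J. Eur. Math. Soc.}, 14, 2012.

\end{thebibliography}

\end{document}
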